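\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{On the number of Tverberg partitions:\\
Sierksma's conjecture fails for four parts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1979, Sierksma conjectured that any $(d+1)(r-1)+1$ points in $\R^d$ have at least
$((r-1)!)^d$ Tverberg partitions into $r$ blocks. We disprove this for $r=4$, and more generally
for the prime powers $r=2^k$ and $r=3^k$ with $k\geq 2$: In all large dimensions, the true minimum is
smaller by an exponential factor. This follows from a similar result on the number of zeros of
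equivariant maps, together with a theorem that converts such maps into point sets.
\end{abstract}

\section{Introduction}\label{sec-intro}

Tverberg's theorem~\cite{tverberg} from 1966 guarantees, for every set of $(d+1)(r-1)+1$ points in
$\R^d$, a partition into $r$ blocks whose convex hulls share a point. Let $T_r(d)$ be the least
number of unordered partitions of this kind that such a set can have. Placing $r-1$ points near
each vertex of a $d$-simplex, and one point at its center, gives $T_r(d)\leq((r-1)!)^d$.
\emph{Sierksma's conjecture}~\cite{sierksma} from 1979 says that equality holds; see B\'ar\'any \&
Sober\'on~\cite{survey} for its history. The classical lower bound is due to Vu\v{c}i\'c \&
\v{Z}ivaljevi\'c for primes, and to Hell for prime powers.

\begin{thm}[\cite{vz,hell07}]\label{thm-known}
Let $r=p^k$ be a prime power, and $N=(d+1)(r-1)$. Then
\[ T_r(d)\geq\frac{1}{(r-1)!}\Bigl(\frac{r}{k+1}\Bigr)^{\lceil N/2\rceil}. \]
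\end{thm}

For arbitrary $r$, Hell obtained lower bounds by counting Birch partitions, first without
colors~\cite{hell-birch} and then with colors~\cite{hell-colored}. Recently, Blagojevi\'c \&
Blagojevi\'c~\cite{bb} proved bounds that grow exponentially in $d$ for every $r\geq3$. The
conjecture is true for $d=2$, $r=3$ by Hell~\cite{hell-constraints}, with a new proof by
Sober\'on~\cite{soberon-seven}. The conjectured value is attained by many
configurations~\cite{white,bln}, and the tropical analogue is a theorem~\cite{gm}. A signed count
that would imply the conjecture was announced in the preprint~\cite{sarkaria-cheese}, but the
problem is listed as open in~\cite{bb,soberon-seven}. In the negative direction,
Sober\'on~\cite{soberon-bl} showed that the optimal colored Tverberg theorem does not extend from
primes to $r=4$.

Prime powers are the natural setting for the conjecture, since there the existence of Tverberg
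partitions is forced by a non-zero Euler class~\cite{ozaydin,sarkaria-bu}. We show that
\emph{the conjecture is false in this setting, already for $r=4$.}

\medskip
\emph{Observation.} Let $W=\R^r/\R(1,\dots,1)$, and let $e_1,\dots,e_r\in W$ be the images of the
unit vectors. They sum to zero, and the symmetric group $S_r$ permutes them. Put $n=d+1$ and
$N=n(r-1)$, and lift the given points to vectors $a_0,\dots,a_N\in\R^n$ by appending a
coordinate~$1$. Following Sarkaria~\cite{sarkaria92}, a coloring $x\in[r]^{N+1}$ is an ordered
Tverberg partition if and only if $\sum_i\lambda_i\,a_i\otimes e_{x_i}=0$ for some convex weights
$\lambda_i$.

Now consider the join $X=S_r^{*(N+1)}$. Its points are the formal convex combinations
$\xi=\sum_{i=0}^N\lambda_i\pi_i$ with $\pi_i\in S_r$. It has $(r!)^{N+1}$ facets, and $S_r$ acts freely
on it from the left. The point set defines the equivariant map
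\[ X\to W^n,\qquad \xi\mapsto\textstyle\sum_i\lambda_i\,a_i\otimes e_{\pi_i(1)}. \]
Call a continuous map \emph{regular} if it has finitely many zeros, each in the interior of a facet,
and is affine and invertible near each of them. If the points are \emph{generic}, that is, have
algebraically independent coordinates, then no $N$ of them have a Tverberg partition, so the map
above is regular. If they have $T$ unordered Tverberg partitions, then its number of zeros, divided by
the number of facets, is
\begin{equation}\label{eq-obs}
\frac{r!\,T}{r^{N+1}}=\sigma^n\,\frac{T}{((r-1)!)^d},\qquad\text{where }\sigma:=\frac{r!}{r^r}.
\end{equation}

This suggests dropping the points. Let $\delta_r(n)$ be the least number of zeros of a regular
equivariant map $X\to W^n$, divided by $(r!)^{N+1}$. Sierksma's configuration gives
$\delta_r(n)\leq\sigma^n$. Our first result is that it can be beaten.

\begin{thm}\label{thm-top}
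Let $r=p^k$ with $p\in\{2,3\}$ and $k\geq2$. Then $\delta_r(n)<\sigma^n$ for some $n$.
\end{thm}

The second result says that affine maps can do as well as continuous ones, provided that the
dimension may grow.

\begin{thm}\label{thm-affine}
For $r\geq3$, the following statements are equivalent:
\begin{enumerate}[\rm (i)]
\item $\delta_r(n)<\sigma^n$ for some $n$.
\item $T_r(d)<((r-1)!)^d$ for some $d$.
\item There is a $\gamma<1$ such that $T_r(d)\leq\gamma^d((r-1)!)^d$ for all sufficiently large $d$.
\end{enumerate}
\end{thm}

Together they give the main theorem. Note that a small perturbation of a point set creates no new
Tverberg partitions, so that $T_r(d)$ is attained by a generic set.

\begin{thm}\label{thm-main}
Let $r\in\{4,8,9,16,27,32,\dots\}$ be a power of $2$ or $3$ that is not prime. There is a $\gamma<1$
such that, for all sufficiently large $d$, some set of $(d+1)(r-1)+1$ points in general position in
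$\R^d$ has at most $\gamma^d((r-1)!)^d$ Tverberg partitions into $r$ blocks.
\end{thm}

In particular, there are $3d+4$ points in some $\R^d$ with fewer than $6^d$ Tverberg partitions into
four blocks, and the count announced in~\cite{sarkaria-cheese} cannot hold in general. The proof
gives no explicit dimension, and it does not decide the conjecture for prime $r$.

Section~\ref{sec-top} contains the proof of Theorem~\ref{thm-top}, and Section~\ref{sec-affine} that of
Theorem~\ref{thm-affine}. The two sections are independent. In Section~\ref{sec-rem} we discuss the
remaining prime powers.

\section{Proof of Theorem~\ref{thm-top}}\label{sec-top}

We measure a cohomology class by the size of its smallest cocycle; this is a cosystole in the sense
of Gromov~\cite{gromov}. On the subgroup $(\Z/p)^k$ of $S_r$, the Euler class of $W^2$ is a product of
$r-1$ classes of degree two. We show that a high power of the Euler class can be \emph{divided} by
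each of these factors at a small cost. Doing all $r-1$ divisions gives a lower power of the Euler
class, and for $p\leq 3$ the resulting cocycle is smaller than Sierksma's.

Let $G$ be a finite group, $\nu_G=\sum_{g\in G}g$, let $I\subset\Z G$ be the augmentation ideal, and
$J=\Z G/\Z\nu_G$. We write $e_x$ for $x\in G$ as an element of $\Z G$ or of $J$. Tensor products are
over $\Z$, with the diagonal action. Give $J$ degree $1$ and $I$ degree $-1$. We use dimension
shifting in Tate cohomology~\cite[Ch.~VI]{brown} in the following form. If $K$ and $L$ are tensor
products of copies of $I$ and $J$, then
\[ \hat H^{\deg L-\deg K}(G;\Z)\cong
\{G\text{-maps }f:K\to L\}\,/\,\{\text{maps that factor through a projective}\}. \]
Up to sign, the class $[f]$ is multiplicative under composition and under tensor products. Signs will
play no role. There are two special cases. An invariant element $U\in J^{\otimes N}$ has a class
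$[U]\in H^N(G;\Z)$, which vanishes if and only if $U\in\nu_GJ^{\otimes N}$. An element
$B\in J^{\otimes(N+1)}$ with $\nu_GB=0$ defines a map $J\to J^{\otimes(N+1)}$, $e_1\mapsto B$. Its class
$[B]\in H^N(G;\Z)$ depends only on the image of $B$ in the coinvariants.

For $U\in J^{\otimes N}$, let $|U|$ be the least number of terms
$\pm e_{x_1}\otimes\dots\otimes e_{x_N}$ with sum $U$. For $\alpha\in H^N(G;\Z)$ with $N\geq1$, put
\[ \|\alpha\|=|G|^{-N}\min\{|U|: U\in J^{\otimes N}\text{ invariant},\ [U]=\alpha\}. \]

\begin{lem}\label{lem-norm}
\begin{enumerate}[\rm (i)]
\item $\|\alpha\alpha'\|\leq\|\alpha\|\,\|\alpha'\|$.
\item If $B\in J^{\otimes(N+1)}$ and $\nu_GB=0$, then $\|[B]\|\leq|G|^{-N}|B|$.
\item The transfer from a subgroup $H$ satisfies $\|\tr\alpha\|\leq[G:H]\,\|\alpha\|$.
\item If $\alpha$ is the Euler class of an oriented representation $V$ of dimension $N\geq2$, then
some regular equivariant map $G^{*(N+1)}\to V$ has exactly $\|\alpha\|\,|G|^{N+1}$ zeros.
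\end{enumerate}
\end{lem}

\begin{proof}
For (i), take the tensor product of the two representatives. For (ii), write
$B=\sum_xe_x\otimes B_x$ with $\sum_x|B_x|=|B|$, and put $U=\sum_xx^{-1}B_x$. Then
$0=\nu_GB=\sum_ge_g\otimes gU$, so $U$ is invariant. In the coinvariants $B$ equals $e_1\otimes U$.
Hence $[B]=\pm[U]$, and $|U|\leq|B|$.

The augmented cochain complex of $G^{*(N+1)}$ is the $(N+1)$-st tensor power of $\Z\to\Z G$. So there is
an exact sequence
\[ 0\to\Z\to C^0\to\dots\to C^N=(\Z G)^{\otimes(N+1)}\to J^{\otimes(N+1)}\to0 \]
with free modules $C^i$. Invariant top cochains have the form $\nu_G\tilde B$. Sending
$\nu_G\tilde B$ to the image $B$ of $\tilde B$ identifies $H^N(G^{*(N+1)}/G;\Z)$ with the coinvariants of
$J^{\otimes(N+1)}$. The restriction of classes from $BG$ is the dimension shift along this sequence,
so it sends $[B]$ to $\pm\nu_G\tilde B$. By (ii), and by taking $B=e_1\otimes U$, we find that
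$\|\alpha\|$ is the least mean absolute value of an invariant function $c:G^{N+1}\to\Z$ that represents
$\alpha$ on $G^{*(N+1)}$.

For (iii), pull back an optimal $c$ along an $H$-map $G\to H$. This preserves the mean absolute value.
Then sum over the cosets of $H$.

For (iv), note that $\alpha$ restricts to the primary obstruction for equivariant maps to
$V\setminus\{0\}$. Every cocycle $c$ in this class is the obstruction cocycle of some equivariant map from
the $(N-1)$-skeleton to $V\setminus\{0\}$, see~\cite[Sect.~II.3]{dieck}. By Hopf's degree theorem,
this map extends regularly over a facet $x$ with $|c(x)|$ zeros. Do this for one facet in each orbit.
\end{proof}

From now on, let $r=p^k\geq3$. Identify $[r]$ with the group $E=(\Z/p)^k$, written multiplicatively,
so that $E\subset S_r$ acts by translations. These are even permutations. Let $w\in H^{r-1}(E;\Z)$ be
the Euler class of $W$, and take $G=E$ above. Since $J$ is the dual of $I$, we may define
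$D\in J^{\otimes(r-1)}$ and $D_{ab}\in J^{\otimes(r-2)}$, for $a,b\in E$, as multilinear forms on
$I\subset\Z E$:
\[ D(f_1,\dots,f_{r-1})=\det(e_a,f_1,\dots,f_{r-1}),\qquad D_{ab}=D(e_b-e_a,\,\cdot\,,\dots,\cdot\,). \]
The form $D$ does not depend on $a$, since $I$ has rank $r-1$, and it is invariant. For all
$a,b,c,g\in E$ we have
\begin{equation}\label{eq-D}
\begin{gathered}
D=\sum_{x\in E}e_x\otimes D_{ax},\qquad D_{ab}+D_{bc}=D_{ac},\qquad D_{aa}=0,\\
gD_{ab}=D_{ga,gb},\qquad |D_{ab}|\leq(r-2)!.
\end{gathered}
\end{equation}
The linear map $E^{*r}\to W$ that sends each vertex $x$ to $e_x$ vanishes exactly at the centers of
the facets that are permutations of $E$, and the local degree is the sign of the permutation. Thus
$[D]=\pm w$ and $\|w\|\leq(r-1)!/r^{r-1}=\sigma$. Sierksma's configuration corresponds to the tensor
powers of $D$.

A proper subgroup of $E$ fixes a non-zero vector of $W$, so $w$ restricts to zero on it. The key
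lemma says that for high powers of $D$, this vanishing can be witnessed almost without cancellation.

\begin{lem}\label{lem-key}
Let $H\subsetneq E$ be a subgroup of order $h$, and $\varepsilon>0$. For all large $t$, there is an
$A\in J^{\otimes t(r-1)}$ with
\[ D^{\otimes t}=\nu_HA\qquad\text{and}\qquad h\,|A|\leq(1+\varepsilon)((r-1)!)^t. \]
\end{lem}

\begin{proof}
The argument imitates the coupling proof that a Markov chain forgets its starting point. Fix a
homomorphism $\rho:E\to H$ that is the identity on $H$. For $a,b\in H$, let $S^0_{ab}$ be $1$ if $a=b$
and $0$ otherwise, and define
\[ S^t_{ab}=\sum_{x\in E}e_x\otimes D_{ax}\otimes S^{t-1}_{\rho(x),b}. \]
By~\eqref{eq-D} and induction,
\[ \sum_bS^t_{ab}=D^{\otimes t},\qquad \sum_b|S^t_{ab}|\leq((r-1)!)^t,\qquad
gS^t_{ab}=S^t_{ga,gb}\ \text{ for }g\in H. \]
From $D_{ax}-D_{a'x}=D_{aa'}$ and $\sum_xe_x=0$ we get
\[ S^t_{ab}-S^t_{a'b}=\sum_{x\in E}e_x\otimes D_{aa'}\otimes
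\bigl(S^{t-1}_{\rho(x),b}-S^{t-1}_{1,b}\bigr). \]
The $r/h\geq2$ terms with $\rho(x)=1$ vanish. Therefore
$\Delta_t=\max_{a,a'}\sum_b|S^t_{ab}-S^t_{a'b}|$ satisfies $\Delta_t\leq(r-2)(r-2)!\,\Delta_{t-1}$, and so
$\Delta_t=o(((r-1)!)^t)$.

Now $\nu_HS^t_{11}=\sum_aS^t_{aa}$. The remainder
$R=D^{\otimes t}-\nu_HS^t_{11}=\sum_a(S^t_{1a}-S^t_{aa})$ is $H$-invariant, and
\[ |R|\leq h\Delta_t,\qquad h\,|S^t_{11}|=\sum_a|S^t_{aa}|\leq((r-1)!)^t+h\Delta_t. \]
As $w$ restricts to zero on $H$, we can write $D=\nu_HA_0$ with $A_0$ independent of $t$. Since $D$ and
$R$ are $H$-invariant,
\[ D^{\otimes(t+1)}=D\otimes\nu_HS^t_{11}+\nu_HA_0\otimes R
=\nu_H\bigl(D\otimes S^t_{11}+A_0\otimes R\bigr). \]
For large $t$, the element in brackets has the required size.
\end{proof}

For a non-zero homomorphism $\chi:E\to\Z/p$, let $y_\chi\in H^2(E;\Z)$ be its Bockstein, that is, the
Chern class of the corresponding complex character. Put
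\[ \beta=\frac{p\,(2r-p)}{r-1}. \]

\begin{lem}\label{lem-divide}
Let $\varepsilon>0$. For all large $t$, there is a class $\theta_\chi$ with
\[ y_\chi\theta_\chi=\pm w^{2t+1}\qquad\text{and}\qquad
\|\theta_\chi\|\leq(1+\varepsilon)^2\beta\,\sigma^{2t+1}. \]
\end{lem}

\begin{proof}
Let $H=\ker\chi$, of order $h=r/p$, and choose $g$ with $\chi(g)=1$. Put $M=J^{\otimes t(r-1)}$, and write
$U=D^{\otimes t}=\nu_HA$ as in Lemma~\ref{lem-key}. Define
\[ Z=\sum_{a\in H}\Bigl(A\otimes aA\otimes(e_a-e_1)+gA\otimes aA\otimes(e_g-e_a)\Bigr)
\in M\otimes M\otimes I, \]
and consider the $H$-invariant elements
\[ P=\sum_{a\in H}aA\otimes U\otimes e_a,\qquad P'=\sum_{a\in H}U\otimes aA\otimes e_a \]
of $M\otimes M\otimes\Z E$. Using $gU=U$, we find
\[ \nu_HZ=(P'-P)+(gP-P')=(g-1)P. \]
Hence $\nu_EZ=0$, and $e_1\mapsto Z$ defines a map $\zeta:J\to M\otimes M\otimes I$.

We claim that $y_\chi[\zeta]=\pm w^{2t}$. Regard $\chi(b)$ as an integer in $\{0,\dots,p-1\}$, and let
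$\kappa:I\to J$ be given by
\[ \kappa(e_b-e_1)=\sum_{0\leq j<\chi(b)}g^j\nu_He_1. \]
Read in $\Z E$, the right-hand side is a $1$-cochain in $b$ whose coboundary is $\nu_E$ times the carry
cocycle $\lfloor(\chi(b)+\chi(b'))/p\rfloor$. So $\kappa$ is equivariant, and $[\kappa]=\pm y_\chi$.
The sum for $\zeta\kappa$ telescopes to $\zeta\kappa(e_b-e_1)=(b-1)P$. Therefore $\zeta\kappa$ differs
from $U\otimes U\otimes\id_I$ by the restriction to $I$ of the map
\[ \Z E\to M\otimes M\otimes I,\qquad e_1\mapsto P-U\otimes U\otimes e_1. \]
As $\Z E$ is free, $[\zeta\kappa]=\pm[U]^2$. This proves the claim.

Let $\partial:I\to J^{\otimes(r-2)}$ be the map $e_b-e_a\mapsto D_{ab}$. The element
$\sum_xe_x\otimes(e_x-e_1)$ of $J\otimes I=\operatorname{End}(I)$ is the identity, and
$\id\otimes\partial$ sends it to $D$. So $[\partial]=\pm w$. Applying $\partial$ to the last factor of
$Z$ gives
\[ B=\sum_{a\in H}\bigl(A\otimes aA\otimes D_{1a}+gA\otimes aA\otimes D_{ag}\bigr)\in J^{\otimes(N-1)}, \]
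where $N=(2t+1)(r-1)$. We have $\nu_EB=0$, and $\theta_\chi=[B]$ satisfies
$y_\chi\theta_\chi=\pm w^{2t+1}$. Since $D_{11}=0$, the sum for $B$ has at most $2h-1$ non-zero terms.
Lemma~\ref{lem-norm}(ii) now yields
\[ \|\theta_\chi\|\leq r^{2-N}(2h-1)\,|A|^2\,(r-2)!
\leq(1+\varepsilon)^2\,\frac{(2h-1)\,r^2}{h^2(r-1)}\,\sigma^{2t+1}, \]
and the fraction equals $\beta$.
\end{proof}

To return from $E$ to $S_r$ we need one more lemma. It is close to known results on the image of the
transfer, compare~\cite{carlson}. We deduce it from Quillen's theorem~\cite{quillen}: A mod~$p$
cohomology class of a finite group is nilpotent if it restricts to zero on all elementary abelian
$p$-subgroups.

Let $u\in H^{2(r-1)}(S_r;\Z)$ be the Euler class of $W^2=W\otimes\mathbb C$. Over $E$, this
representation is the sum of the non-trivial characters. Thus
\begin{equation}\label{eq-product}
u|_E=\pm w^2=\pm\prod_{\chi\neq0}y_\chi.
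\end{equation}

\begin{lem}\label{lem-transfer}
Some power of $u$ lies in the image of the transfer from $E$ to $S_r$.
\end{lem}

\begin{proof}
Let $S$ be the symmetric algebra of $H^2(E;\Z)\cong\F_p^k$. Its homogeneous elements of positive degree
define integral classes of $E$. The normalizer of $E$ acts on $S$ through
$\Gamma=\mathrm{GL}_k(\F_p)$. By~\eqref{eq-product}, $u|_E$ is given by $\Pi\in S^\Gamma$, which up to
sign is the product of all non-zero linear forms.

A point of $\overline{\F}_p^{\,k}$ with $\Pi\neq0$ has coordinates that are linearly independent over
$\F_p$, so its $\Gamma$-orbit is free. By interpolation, some trace $\sum_{\gamma\in\Gamma}\gamma f$ with
$f\in S$ is non-zero at this point. The traces form a homogeneous ideal of $S^\Gamma$, and $S$ is
integral over $S^\Gamma$. By the Nullstellensatz, $\Pi^j=\sum_\gamma\gamma f$ for some $j\geq1$ and some
homogeneous $f$.

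Put $z=u\,(u^j-\tr f)$. On an intransitive subgroup, $u$ and hence $z$ restrict to zero. A transitive
elementary abelian $p$-subgroup is conjugate to $E$. Transfers to $E$ from proper subgroups vanish
mod~$p$, so the double coset formula gives $(\tr f)|_E=\sum_\gamma\gamma f$ mod~$p$. Thus $z$ restricts
to zero mod~$p$ on $E$ as well. By Quillen's theorem, some power of $z$ is divisible by $p$.

The Sylow subgroups for primes other than $p$ are intransitive, so the additive order of $u$ is a power
of $p$. It follows that $z$ is nilpotent. The image of the transfer is an ideal, and modulo this ideal
$z=u^{j+1}$. Hence the ideal contains a power of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-top}]
We first check that
\begin{equation}\label{eq-gain}
\beta<\sigma^{-2/(r-1)}.
\end{equation}
Since $\sigma^{-1}=\prod_{j=1}^{r-1}(1+1/j)^j$, the right-hand side increases with $r$. For $p=2$ we have
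$\beta=4$, and the case $r=4$ reads $4^3<(32/3)^2$. For $r=9$, the inequality reads $(45/8)^4<9^9/9!$,
where the two sides are $1001.1\ldots$ and $1067.6\ldots$ For $p=3$ and $r\geq27$ we have $\beta<6$,
and the right-hand side exceeds $6$ already at $r=16$.

Choose $\varepsilon>0$ with $c:=((1+\varepsilon)^2\beta)^{r-1}\sigma^2<1$, and $t\geq1$ so large that
Lemma~\ref{lem-divide} applies to all $r-1$ non-zero $\chi$. Put $\Theta=\prod_\chi\theta_\chi$ and
$q=(2t+1)(r-1)-2$. By~\eqref{eq-product} and Lemma~\ref{lem-norm}(i),
\[ w^2\Theta=\pm w^{q+2},\qquad \|\Theta\|\leq c\,\sigma^q. \]
By induction, $w^{2+jq}=\pm w^2\Theta^j$. Therefore $\|w^{2+jq}\|\leq c^j\sigma^{2+jq}$ for all $j$.

Write $u^m=\tr\alpha$ by Lemma~\ref{lem-transfer}. For even $j$, put $n=2m+2+jq$. The Euler class of
$W^n$ is $u^{n/2}=\pm\tr(\alpha\,w^{2+jq})$. By Lemma~\ref{lem-norm},
\[ \delta_r(n)\leq\|u^{n/2}\|\leq[S_r:E]\,\|\alpha\|\,\sigma^{-2m}\cdot c^j\sigma^n, \]
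which is less than $\sigma^n$ for large $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm-affine}}\label{sec-affine}

Let $r\geq3$. Clearly (iii) implies (ii), and (ii) implies (i) by~\eqref{eq-obs}. The main task is to
show that (i) implies (ii). We construct a small configuration, called a \emph{unit}, which has exactly
Sierksma's number of solutions, but whose average solution depends non-linearly on an input. As in a
neural network, compositions of this one non-linear function approximate every equivariant map. We then
replace each occurrence of the function by many units, and show that almost all solutions follow the
average.

A \emph{system} is a real matrix with $m$ rows and $m(r-1)+1$ columns $a_i$. We read it as $m$ linear
equations $\sum_ia_i\otimes z_i=0$, where each unknown has the form $z_i=\lambda_ie_{x_i}$ with a
\emph{weight} $\lambda_i\geq0$ and a \emph{color} $x_i\in[r]$. The equations say that the weighted sum
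of the columns of a given color is the same for all $r$ colors. A coloring is \emph{feasible} if it
admits a non-zero solution.

\begin{lem}\label{lem-system}
If a system with $m\geq2$ rows has $f<r\,((r-1)!)^m$ feasible colorings, then
$T_r(m-1)\leq f/r!<((r-1)!)^{m-1}$.
\end{lem}

\begin{proof}
Suppose that the columns do not lie in an open half-space. By Carath\'eodory's theorem, at most $m+1$
of them have the origin in their convex hull. Every coloring that is constant on these columns is
feasible, so $f\geq r\cdot r^{m(r-2)}\geq r\,((r-1)!)^m$, a contradiction. Hence we can rescale the
columns into an affine hyperplane that avoids the origin. Then the feasible colorings are the ordered
Tverberg partitions. A small perturbation makes the points distinct.
\end{proof}

\begin{proof}[Proof that (ii) implies (iii)]
Let $(A_1\mid a_1)$ and $(A_2\mid a_2)$ be systems with $rf_1$ and $rf_2$ feasible colorings, such that the
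last unknown is non-zero in every non-zero solution. Then
\[ \begin{pmatrix}A_1&0&a_1\\0&A_2&a_2\end{pmatrix} \]
is a system with the same property, and it has at most $rf_1f_2$ feasible colorings. By (ii), some
generic point set gives such a system with $m_0$ rows and $f_1=c\,((r-1)!)^{m_0}$, where $c<1$. The
one-row system $(1,\dots,1)$ has $f_2=(r-1)!$. Combining copies of these two and applying
Lemma~\ref{lem-system}, we get $T_r(d)\leq c^{\lfloor(d+1)/m_0\rfloor}((r-1)!)^d$ for $d+1\geq m_0$.
\end{proof}

For $y\in W$, let $\hat y\in\R^r$ be the representative whose smallest coordinate is $0$. Put
$Q=((r-1)!)^4$, and write $t^\pm=\max(\pm t,0)$.

\begin{lem}\label{lem-unit}
There is a \emph{unit}, consisting of four linear equations in $4(r-1)$ unknowns and an \emph{input}
$(y,y')\in W^2$, together with a linear combination of the unknowns called the \emph{output}, and a
finite set $\cH$ of non-zero linear forms on $W^2$, with the following properties:
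\begin{enumerate}[\rm (a)]
\item The norm of every solution is at most a constant times the norm of the input.
\item For each open chamber of $\cH$, there are $Q$ colorings such that, for every input in this
chamber, exactly these colorings admit a solution. For each of them the solution is unique, and linear
in the input.
\item The average of these $Q$ outputs is
\[ \Phi(y,y')=\sum_{x\neq x'}\psi(\hat y_x,\hat y'_{x'})\,(e_x+e_{x'}). \]
Here $\psi$ is continuous, positively homogeneous and piecewise linear on $\R_{\geq0}^2$, with
$\psi(f,g)=(3g-f)^+$ for $g\leq2f$, and $\psi(f,g)=0$ for $g\geq3f$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the vectors $c=(1,-1)$, $c'=(1,1)$, $a_1=(1,-3)$, $b_1=(1,3)$, and $a_j=(1,-2)$, $b_j=(1,2)$ for
$2\leq j\leq r-1$. The unknowns are $s_j,s_j',u_j,v_j$ for $1\leq j\leq r-1$, and the equations are
\[ \sum_js_j=y,\qquad\sum_js_j'=y',\qquad
\sum_ja_j\otimes u_j+\sum_kb_k\otimes v_k+c\otimes s_1+c'\otimes s_1'=0. \]
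The $s_j$ miss a color, so their total weights in the $r$ colors are the coordinates of $\hat y$. If $y$
has a unique smallest coordinate, there are $(r-1)!$ solutions: The $s_j$ take the other $r-1$ colors in
any order. The same holds for $y'$.

Let $s_1=fe_x$ and $s_1'=ge_{x'}$. In a solution of the last two equations, let $P\in\R^2$ be the common
weighted sum of the colors. If $P=0$, then all weights vanish. Otherwise, the slope of $P$ lies strictly
between $-2$ and $2$, since there are too few $a_j$ and too few $b_k$ to give one to each color. So every
color that contains neither $c$ nor $c'$ with positive weight needs an $a_j$ and a $b_k$ with positive
weights. In particular, $f=g=0$ forces all weights to vanish. Property (a) follows by compactness.

Now let $f,g>0$. If $x=x'$, then each of the other $r-1$ colors takes one $a_j$ and one $b_k$, and
$P=fc+gc'$. This gives $((r-1)!)^2$ solutions.

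If $x\neq x'$, then at most one $a_j$ and one $b_k$ are left for the colors $x$ and $x'$. Define
$\alpha_{jk},\beta_{jk}$ by $gc'-fc=\alpha_{jk}a_j+\beta_{jk}b_k$. Then $\alpha_{jk}$ is a positive
multiple of $g-2f$ or of $g-3f$, and $\beta_{jk}$ is a positive multiple of $2g-f$ or of $3g-f$. Assume that
$g/f\notin\{\frac13,\frac12,2,3\}$. Then both vectors are needed, and
\[ u_j=\alpha_{jk}^+e_x+\alpha_{jk}^-e_{x'},\qquad v_k=\beta_{jk}^+e_x+\beta_{jk}^-e_{x'}, \]
\[ P=fc+\alpha_{jk}^+a_j+\beta_{jk}^+b_k=gc'+\alpha_{jk}^-a_j+\beta_{jk}^-b_k. \]
The slope of $P$ lies in $[-1,1]$. This is clear if $\alpha_{jk}$ and $\beta_{jk}$ have the same sign.
Otherwise $\alpha_{jk}<0<\beta_{jk}$, and each expression for $P$ gives one of the two inequalities. So the
remaining vectors can be distributed in pairs over the remaining $r-2$ colors in any way, with uniquely
determined positive weights. Again there are $(r-1)^2((r-2)!)^2=((r-1)!)^2$ solutions. This proves (b),
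where $\cH$ consists of the non-zero forms $y_a-y_b$, $y'_{a'}-y'_{b'}$, and
$y'_{a'}-y'_{b'}-\tau(y_a-y_b)$ with $\tau\in\{\frac13,\frac12,2,3\}$.

We now average $u_1$ over these $((r-1)!)^2$ solutions. Let $\ell_k$ be the linear form with
$\ell_k(a_1)=1$ and $\ell_k(b_k)=0$, and let $\ell$ be the mean of the $\ell_k$. For $x=x'$, the average is
$-\ell(fc+gc')e_x/(r-1)$. For $x\neq x'$, we have $j=1$ with probability $1/(r-1)$. Otherwise $u_1$ has
one of the other $r-2$ colors, whose vectors sum to $-(e_x+e_{x'})$, and it has weight $\ell_{k'}(P)$ for
some $k'\neq k$. In both cases the average is
\[ \frac{1}{r-1}\Bigl(-\ell(c)\,s_1-\ell(c')\,s_1'+1_{x\neq x'}\,\psi_0(f,g)\,(e_x+e_{x'})\Bigr), \]
where
\[ \psi_0=\operatorname*{mean}_k\,\alpha_{1k}^+-\operatorname*{mean}_{k\neq k'}\,
\ell_{k'}\bigl(\alpha_{2k}^+a_2+\beta_{2k}^+b_k\bigr). \]
For $g\geq3f$, all $\alpha_{jk},\beta_{jk}$ are non-negative, and both means equal $\ell(gc'-fc)$. So
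$\psi_0=0$ there. For $g\leq2f$, all $\alpha_{jk}^+$ vanish, and only the pairs with $k=1$ or $k'=1$
contribute:
\[ \psi_0=-\frac{(3g-f)^+}{r-1}\Bigl(\frac15\cdot\frac{-1}{5}+\frac14\cdot\frac16\Bigr)
=-\frac{(3g-f)^+}{600\,(r-1)}. \]
Put $\psi=-600(r-1)\psi_0$; it vanishes on both axes. Averaging also over the solutions of the first two
equations, we see that the mean of $u_1$ is a non-zero multiple of $\Phi(y,y')$ plus a linear
combination of $y$ and $y'$. Since $y=\sum s_j$ and $y'=\sum s_j'$, a linear combination of the
unknowns has mean $\Phi(y,y')$.
\end{proof}

Assume (i) from now on. Fix $n$, $N=n(r-1)$, $X=S_r^{*(N+1)}$, and a regular equivariant map
$F_0:X\to W^n$ with $\kappa<\sigma^n(r!)^{N+1}$ zeros. Let $\cF$ be the smallest real vector space of maps
$X\to W$ that contains the maps
\[ z_{ik}(\xi)=\lambda_ie_{\pi_i(k)}\qquad(0\leq i\leq N,\ k\in[r]) \]
and is closed under $(F,F')\mapsto\Phi(F,F')$. Its members are equivariant, continuous and piecewise
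linear. Let $\cS_i$ be the space of invariant functions $f:X\to\R$ such that $|f|$ is bounded by a multiple
of $\lambda_i$, and $fe_{\pi_i(k)}\in\cF$ for all $k$. Note that $\lambda_i\in\cS_i$.

\begin{lem}\label{lem-dense}
The space $\cS_i$ is closed under $\max$ and $\min$. It contains $\psi(s\lambda_i,\lambda_j)$ for all
$s>0$ and $j\neq i$. It is uniformly dense among the continuous invariant functions that vanish where
$\lambda_i=0$. Moreover, $\cF$ is uniformly dense among the continuous equivariant maps $X\to W$.
\end{lem}

\begin{proof}
For $f,g\geq0$ we have $\Phi(fe_a,ge_b)=1_{a\neq b}\,\psi(f,g)(e_a+e_b)$. We also use
$\sum_{b\neq a}(e_a+e_b)=(r-2)e_a$.

Suppose that $f$ is invariant, $|f|\leq K\lambda_i$, and $fe_{\pi_i(k)}\in\cF$ for \emph{one} $k$. For
$l\neq k$, the space $\cF$ contains
\[ \Phi\bigl(3K\lambda_ie_{\pi_i(l)},\,(K\lambda_i+f)e_{\pi_i(k)}\bigr)
=3f^+\,(e_{\pi_i(k)}+e_{\pi_i(l)}). \]
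Summing over $l$ gives $f^+e_{\pi_i(k)}\in\cF$, and hence $f^+\in\cS_i$. Likewise $f^-\in\cS_i$. So
$f\in\cS_i$, and $\cS_i$ is closed under $\max$ and $\min$.

Let $\varphi=\psi(s\lambda_i,\lambda_j)$; it is bounded by a multiple of $\min(\lambda_i,\lambda_j)$. With
$a=\pi_i(k)$ and $b=\pi_j(l)$, we have $1_{a\neq b}\,\varphi\,(e_a+e_b)\in\cF$. Summing over $l$, and over
$k$, shows that $\varphi e_a$ and $\varphi e_b$ lie in $\cF$. Subtracting gives $1_{a=b}\,\varphi\,e_a\in\cF$. By
the previous paragraph, $\varphi$ and all functions $1_{\pi_i(k)=\pi_j(l)}\,\varphi$ lie in $\cS_i$.

At a point with $\lambda_i>0$, the quotients of these functions by $\lambda_i$, for all $s>0$, determine
$\lambda_j/\lambda_i$. If $\lambda_j>0$, they also determine $\pi_i^{-1}\pi_j$. So they determine the orbit
of the point. Consequently, a continuous invariant function that vanishes where $\lambda_i=0$ agrees at
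any two given points with a member of $\cS_i$. The lattice form of the Stone--Weierstrass
theorem~\cite{stone} gives the density of $\cS_i$.

Finally, a continuous equivariant map $F$ equals $\sum_{i,k}f_{ik}e_{\pi_i(k)}$, with the continuous
invariant functions $f_{ik}=\lambda_i\hat F_{\pi_i(k)}$. Approximate each $f_{ik}$ from $\cS_i$.
\end{proof}

A map $F\in\cF^n$ is computed by a \emph{network}
\begin{equation}\label{eq-network}
Y_t=\Phi\bigl(\Lambda_t(\xi,Y_1,\dots,Y_{t-1})\bigr)\quad(1\leq t\leq L),\qquad
F=\Lambda(\xi,Y_1,\dots,Y_L).
\end{equation}
Here each component of $\Lambda_t\in W^2$ and of $\Lambda\in W^n$ is a real linear combination of the
$z_{ik}(\xi)$ and of the listed $Y$'s. Call an interior point of a facet \emph{smooth} if, near this
point, each function $h(\Lambda_t(\xi,Y(\xi)))$ with $h\in\cH$ is either nowhere zero or identically zero.

\begin{lem}\label{lem-network}
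There is a network whose map $F$ has at most $\kappa$ zeros, all of them smooth.
\end{lem}

\begin{proof}
Let $\xi_0$ be a zero of $F_0$, and put $s_j=\lambda_j(\xi_0)/\lambda_0(\xi_0)$. Near $\xi_0$ we have
$\psi(s_j\lambda_0,\lambda_j)=3\lambda_j-s_j\lambda_0$. So every affine function on the facet agrees near
$\xi_0$ with a member of $\cS_0$. Fix an orthonormal basis $v_1,\dots,v_N$ of $W^n$ for an invariant
inner product. On a small open ball $B$ around $\xi_0$, we can write $F_0=\sum_qf_q\,\pi_0v_q$ with
$f_q\in\cS_0$. We take $B$ so small that the orbits of the balls for different orbits of zeros are
disjoint.

The function $b_0=\min_{j\geq1}|\psi(s_j\lambda_0,\lambda_j)|\in\cS_0$ is positive at $\xi_0$, and
$\lambda_0>0$ on its compact support. By Lemma~\ref{lem-dense}, some $b_1\in\cS_0$ is positive at $\xi_0$
and negative on the part of this support outside $S_rB$. Then $b=\min(b_0,b_1)^+\in\cS_0$ is positive at
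$\xi_0$ and vanishes outside $S_rB$. The map
\[ \sum_q\max\bigl(-b,\min(f_q,b)\bigr)\,\pi_0v_q\in\cF^n \]
equals $F_0$ near $\xi_0$, vanishes outside $S_rB$, and has non-negative inner product with $F_0$. Sum
these maps over the orbits of zeros. We obtain $G\in\cF^n$ with $\langle G,F_0\rangle\geq0$ everywhere,
and $G=F_0$ on small open balls $B_1,\dots,B_\kappa$ around the zeros, on which $F_0$ is affine and
invertible.

By Lemma~\ref{lem-dense}, there is an $F_1\in\cF^n$ with $|F_1-F_0|<|F_0|$ outside these balls. Put
$F=F_1+KG+\lambda_0\pi_0v$, with $K$ large and $v\in W^n$ small. Outside the balls we have
$\langle F,F_0\rangle>0$. On each ball $F$ is injective, because $F_1$ is Lipschitz. So $F$ has at most
$\kappa$ zeros.

The non-smooth points lie in a polyhedron of dimension less than $N$, which does not depend on $v$. A
zero $\xi$ determines $v=-\pi_0^{-1}(F_1+KG)(\xi)/\lambda_0$. Hence for almost all $v$, all zeros are smooth.
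\end{proof}

\begin{proof}[Proof that (i) implies (ii)]
Take the network~\eqref{eq-network} from Lemma~\ref{lem-network}; we may assume $L\geq1$. We turn it into a
system, and bound the number of feasible colorings.

\medskip
\textbf{Step 1: Parameters.} For $v=(v_0,\dots,v_N)\in(W^2)^{N+1}$, put
$q_v(\xi)=\sum_i\lambda_i\pi_iv_i\in W^2$. Its components are linear combinations of the $z_{ik}(\xi)$.
Choose a small closed ball $U$ around each zero of $F$, and a small open ball $V\subset(W^2)^{N+1}$, such
that for all $h\in\cH$ and all $t$:
\begin{itemize}
\item $h(\Lambda_t(\xi,Y(\xi)))$ is nowhere zero or identically zero on $U$;
\item $h(q_v(\xi))$ is bounded away from zero on $V\times U$.
\end{itemize}
Call $(\xi,\bar Y)\in X\times W^L$ \emph{$t$-close} if $|\bar Y_s-Y_s(\xi)|\leq\eta_s$ for all $s\leq t$. Here
we choose positive numbers
\[ \eta_L\gg\varepsilon_L\gg\eta_{L-1}\gg\varepsilon_{L-1}\gg\dots\gg\eta_1\gg\varepsilon_1 \]
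in this order, each so small that the following holds:
\begin{enumerate}[(A)]
\item If $(\xi,\bar Y)$ is $L$-close and $\Lambda(\xi,\bar Y)=0$, then $\xi$ lies in one of the balls $U$.
\item If $(\xi,\bar Y)$ is $(t-1)$-close and $v\in V$, then $\iota=\Lambda_t(\xi,\bar Y)+\varepsilon_tq_v(\xi)$
satisfies $|\Phi(\iota)-Y_t(\xi)|\leq\eta_t/2$. If moreover $\xi\in U$, then $\iota$ lies in an open
chamber of $\cH$ that depends only on $U$ and $t$.
\end{enumerate}
The last condition can be met: If $h(\Lambda_t(\xi,Y(\xi)))$ is nowhere zero on $U$, then it determines the
sign of $h(\iota)$. Otherwise $h(q_v(\xi))$ does, because $\varepsilon_t\gg\eta_{t-1}$.

Let $K$ be a large integer, to be fixed in Step~4, and choose generic $v^1,\dots,v^K\in V$. We claim that
for all $\xi\in X$, $y\in W^2$, $\varepsilon>0$ and $h\in\cH$, at most $N+1$ indices $j$ satisfy
$h(y+\varepsilon q_{v^j}(\xi))=0$. Indeed, $N+2$ such indices would give a square matrix with rows
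$(1,h(\pi_0v_0^j),\dots,h(\pi_Nv_N^j))$ that annihilates the non-zero vector
$(h(y),\varepsilon\lambda_0,\dots,\varepsilon\lambda_N)$. There are only finitely many such matrices, and for
generic $v^j$ they are all invertible.

\medskip
\textbf{Step 2: The system.} Let $M$ be a multiple of $K$. The system has three parts.
\begin{itemize}
\item There are $r(N+1)$ unknowns $z_{ik}$, and $N+1$ equations $\sum_kz_{ik}=0$. Their solutions are
$z_{ik}=\lambda_ie_{\pi_i(k)}$ with $\lambda_i\geq0$ and $\pi_i\in S_r$.
\item For each $t\leq L$ there is a \emph{layer} of $M$ units. For each $j\leq K$, exactly $M/K$ of them
have the input $\Lambda_t(\xi,\bar Y_1,\dots,\bar Y_{t-1})+\varepsilon_tq_{v^j}(\xi)$. Here $\bar Y_s$ is the
average output of layer $s$, and each $z_{ik}(\xi)$ is replaced by the unknown $z_{ik}$.
\item There are $n$ further equations $\Lambda(\xi,\bar Y)=0$.
\end{itemize}
All equations are linear, with real coefficients. There are $m=N+1+4LM+n$ of them, and the number of
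unknowns is $r(N+1)+4LM(r-1)=m(r-1)+1$, as required. By Lemma~\ref{lem-unit}(a), a non-zero solution
has some $\lambda_i>0$. We normalize it by $\sum_i\lambda_i=1$. It then defines a point
$(\xi,\bar Y)$, which lies in a compact set $\Omega\subset X\times W^L$ that is independent of $K$ and $M$.

\medskip
\textbf{Step 3: Close solutions.} Suppose that $(\xi,\bar Y)$ is $L$-close. By (A), $\xi$ lies in one of at
most $\kappa$ balls $U$, and this ball determines the colors of the $z_{ik}$. By (B) and
Lemma~\ref{lem-unit}(b), each unit then has only $Q$ possible colorings. So at most $\kappa\,Q^{LM}$
colorings admit such a solution.

\medskip
\textbf{Step 4: The other solutions.} Call the output of a unit minus $\Phi$ of its input the
\emph{error} of the unit. On $\Omega$, all errors are bounded by a constant $C$ that is independent of $K$
and $M$. Put $\eta=\eta_1/2$. If a solution is not $L$-close, take the least $t$ for which it is not
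$t$-close. By (B), the errors in layer $t$ have a sum of norm at least $\eta M$.

Fix $\omega\in\Omega$, and put $k_0=(N+1)|\cH|$. Call a unit \emph{exceptional} if its input at $\omega$ is
not in an open chamber. By Step~1, each layer has at most $k_0M/K$ exceptional units. Choose a
neighborhood $O$ of $\omega$, independent of $M$, on which the inputs of the other units stay in their
chambers, and on which their errors, for each of the $Q$ colorings, differ by at most $\eta/4$ from the
values at $\omega$. Assume that $K\geq4Ck_0/\eta$. Then the coloring of a solution in $O$ that is not
$L$-close has the following property: In some layer, the errors \emph{at $\omega$} of the
non-exceptional units have a sum of norm at least $\eta M/2$.

Choose the colorings of the non-exceptional units independently and uniformly among their $Q$
possibilities. Their errors at $\omega$ are independent and bounded by $C$. They have mean zero by
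Lemma~\ref{lem-unit}(c). Apply Hoeffding's inequality~\cite{hoeffding} to each coordinate. The above
property then has probability at most $2rL\exp(-c_1M)$, where $c_1>0$ depends only on $\eta$, $C$ and $r$. We
allow all colorings for the $z_{ik}$ and for the exceptional units. So the solutions in $O$ that are not
$L$-close account for at most
\[ r^{r(N+1)}\cdot r^{4(r-1)Lk_0M/K}\cdot2rL\exp(-c_1M)\cdot Q^{LM} \]
colorings. Now fix $K$ so large that also $r^{4(r-1)Lk_0/K}<\exp(c_1)$. Finitely many neighborhoods $O$
cover $\Omega$, and their number does not depend on $M$. Hence these solutions account for $o(Q^{LM})$
colorings as $M\to\infty$.

\medskip
Altogether, the system has at most $(\kappa+o(1))\,Q^{LM}$ feasible colorings. On the other hand,
\[ r\,((r-1)!)^m=r\,((r-1)!)^{N+1+n}\,Q^{LM}=\sigma^n(r!)^{N+1}\,Q^{LM}. \]
Since $\kappa<\sigma^n(r!)^{N+1}$, Lemma~\ref{lem-system} gives (ii) for large $M$.
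\end{proof}

\section{Remarks}\label{sec-rem}

The assumptions $p\in\{2,3\}$ and $k\geq2$ enter the proof only through inequality~\eqref{eq-gain}. It
compares the cost $\beta$ of one division with the cost $\sigma^{-2/(r-1)}$ that Sierksma's conjecture
assigns to two degrees. The table shows both numbers, rounded to two decimals.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$r$ & $\beta$ & $\sigma^{-2/(r-1)}$ & Sierksma's conjecture\\ \hline
3  & 4.50 & 4.50 & not decided here\\ \hline
4  & 4.00 & 4.85 & false\\ \hline
5  & 6.25 & 5.10 & not decided here\\ \hline
8  & 4.00 & 5.60 & false\\ \hline
9  & 5.63 & 5.72 & false\\ \hline
16 & 4.00 & 6.20 & false\\ \hline
25 & 9.38 & 6.50 & not decided here\\ \hline
27 & 5.88 & 6.55 & false\\ \hline
\end{tabular}
\end{center}

For fixed $p$ and growing $k$, the two columns tend to $2p$ and to $e^2\approx7.39$. This is why the
argument stops at $p=3$. For prime $r$, the subgroup in Lemma~\ref{lem-key} is trivial, and nothing is
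gained. For $r=3$, the two numbers are exactly equal.

By Theorem~\ref{thm-affine}, the remaining cases are no longer questions about convexity: The conjecture
holds for $r$ in all dimensions if and only if $\delta_r(n)\geq\sigma^n$ for all $n$. For a prime $r$, a single
equivariant map with too few zeros would therefore refute it. Conversely, any proof for point sets would
also bound the number of zeros of all regular equivariant maps.

The gain in Theorem~\ref{thm-top} is spread over the many dimensions added in Section~\ref{sec-affine}, so
our $\gamma$ is very close to $1$, and the gap to Theorem~\ref{thm-known} remains large. It would be
interesting to know the least $d$ with $T_4(d)<6^d$, and whether the conjecture holds in the plane.

\end{document}
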